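\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\AM}{AM}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tors}{Tors}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\tX}{\widetilde{X}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Exponent of the Artin--Mumford Invariant]{The Exponent of the Artin--Mumford Invariant for Factorial and Nodal Fano Threefolds}
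\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the possible orders of unramified Brauer classes on factorial terminal Fano threefolds. Let $X$ be a complex Fano threefold with terminal Gorenstein singularities which is either factorial or nodal, and let $\tX$ be a resolution. We prove that every torsion element of $H^3(\tX,\ZZ)$ has order at most $6$, and that each order from $1$ to $6$ occurs on a unirational factorial Fano threefold of Picard number one. In particular the primes that occur are exactly $2$, $3$ and $5$, which settles a question of Asok for these threefolds. The upper bound rests on two auxiliary results: an inequality for pencils of K3 surfaces, derived from Borcherds' form of weight $12$, and a count of roots in sublattices of $E_8$.
\end{abstract}

\keywords{Fano threefolds, Brauer group, K3 surfaces, Borcherds products}
\subjclass[2020]{14J45, 14F22, 14J28, 14E08}

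\maketitle

\section{Introduction}

\subsection{Fano threefolds}
All varieties are defined over $\CC$.

\begin{defn}
By a \emph{Fano threefold} we mean a projective threefold $X$ with terminal Gorenstein singularities for which $-K_X$ is ample. Its \emph{genus} $g$ is given by $(-K_X)^3=2g-2$. We call $X$ \emph{factorial} if every Weil divisor on it is Cartier, and \emph{nodal} if its singular points are ordinary double points.
\end{defn}

Terminal Gorenstein threefold singularities are the isolated compound Du Val points, and for them $\QQ$-factoriality implies factoriality (\cite[\S 5.3]{KM}, \cite[Lemma 5.1]{Kawamata}). So the factorial Fano threefolds of Picard number one are exactly the Gorenstein three-dimensional Mori fibre spaces over a point.

\subsection{The Artin--Mumford invariant}

\begin{defn}
Let $X$ be a rationally connected projective variety, with resolution $\tX$. The \emph{Artin--Mumford invariant} of $X$ is the finite group
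\[
\AM(X)=\Tors H^3(\tX,\ZZ)\cong\Br(\tX).
\]
\end{defn}

This group is a stable birational invariant, dual to $\Tors H_2(\tX,\ZZ)$. Artin and Mumford \cite{AM} showed that it contains $\ZZ/2$ for a quartic double solid with ten nodes. Asok \cite[Question 4.9]{Asok} asks which primes can divide its order when $X$ is a rationally connected threefold, and divides the question according to the outcome of the minimal model program. Conic bundles give only $2$-torsion, and del Pezzo fibrations are controlled by the Galois cohomology of the Picard group of the generic fibre (see Lemma \ref{lem:fibrations}). The remaining case is that of a Mori fibre space over a point.

\begin{rem}
The invariant of a smooth Fano threefold is zero. For a nodal one, it measures the failure of the vanishing cycles of the nodes to span a primitive sublattice in the third homology of a smoothing. Boundedness shows that only finitely many groups arise, but does not say which. A sextic double solid may have dozens of nodes, whose vanishing cycles lie in a lattice of rank $104$.
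\end{rem}

\subsection{Main result}

\begin{thm}\label{thm:Main}
\leavevmode
\begin{enumerate}
\item Let $X$ be a Fano threefold which is factorial or nodal. Then every element of $\AM(X)$ has order at most $6$. If moreover $X$ has Picard number one and $-K_X$ is very ample, then every element has order at most $4$.
\item For each $m$ with $1\le m\le 6$ there is a unirational factorial Fano threefold $X$ of Picard number one such that $\AM(X)$ has an element of order $m$.
\end{enumerate}
\end{thm}

For example, the invariant of a nodal quartic threefold has exponent at most $4$, whatever the number and position of the nodes. Together with Lemma \ref{lem:fibrations}, the theorem gives the following.

\begin{cor}
If a smooth projective rationally connected threefold has a Brauer class of order at least $7$, then every Mori fibre space birational to it has a point as its base and has a non-Gorenstein singularity.
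\end{cor}

We prove nothing about that non-Gorenstein case, so this is not a complete answer to Asok's question. Nor do we treat Fano threefolds which are neither factorial nor nodal.

Two further results are proved on the way. One bounds the number of singular members of an anticanonical pencil by the number of roots of a definite lattice (Section \ref{s:Inequality}). The other produces such a lattice with few roots (Section \ref{s:Lattice}).

\begin{rem}
Here is an outline of the proof. An element of order $m$ in $\AM(X)$ forces the vanishing cycles of an anticanonical pencil to lie in a sublattice of index $m$ of the transcendental lattice of the K3 fibre. To this sublattice we attach a modular form which vanishes at the singular members, and whose weight is smaller when $m$ is larger. The Hodge bundle of the pencil has degree one, so the weight bounds the number of singular members from above. The Euler characteristic bounds it from below, and for $m\ge7$ the two bounds are incompatible. For the examples (Section \ref{s:Examples}) we blow up a rational curve on a smooth Fano threefold of genus $2m$ to obtain a genus one fibration of index $2m$, and pass to its relative Picard scheme of degree $m$.
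\end{rem}

\subsection{Relation to other work on the Artin--Mumford invariant}
The $2$-torsion of nodal double solids was studied by Endra\ss\ \cite{Endrass} by means of even sets of nodes. Iliev, Katzarkov and Przyjalkowski \cite{IKP} gave a sextic double solid with $2$-torsion. The earlier examples among Fano threefolds in the above sense that we know of are all examples of $2$-torsion, and we know of no earlier explicit bound for the exponent on this class.

The quasi-pullback of Borcherds' form \cite{Borcherds} was applied to complete families of K3 surfaces by Borcherds, Katzarkov, Pantev and Shepherd-Barron \cite{BKPS}. The idea of lowering its weight by choosing an orthogonal complement with few roots comes from the work of Kond\=o \cite{Kondo} and of Gritsenko, Hulek and Sankaran \cite{GHS} on the Kodaira dimension of moduli spaces. The passage from locally trivial torsors to Brauer classes in Section \ref{s:Examples} follows Dolgachev and Gross \cite{DG}.

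\subsection{Relation to the classical count of nodal surfaces}
A general pencil of hyperplane sections of a smooth quartic threefold has $4\cdot3^3=108$ nodal members. For a smooth sextic double solid the number is $6\cdot5^2=150$. These numbers are $24+84$ and $24+126$, where $84$ and $126$ are the numbers of roots of $D_7$ and $E_7$, the orthogonal complements in $E_8$ of vectors of norm $4$ and $2$. They are cases of equality in \eqref{eq:main} below, with $m=1$. See Maulik and Pandharipande \cite{MP} for the general relation between such counts and modular forms.

\section{Anticanonical Pencils}\label{s:Pencils}

In this section and the next, $X$ is a factorial Fano threefold of Picard number one and genus $g$, and $\tX\to X$ is a resolution which is an isomorphism over the smooth locus $X_{\rm sm}$. As $H^2(\tX,\OO)=0$, the group $H^2(\tX,\ZZ)$ is generated by divisors.

\begin{lem}\label{lem:anticanonical}
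The system $|-K_X|$ defines a morphism $\varphi\colon X\to\PP^{g+1}$. It is either an embedding or a double cover of a variety $W$, where $W$ is $\PP^3$, a smooth quadric, or the cone over the Veronese surface. In the last case $-K_X=2H$, and the preimage of the vertex is one smooth point, at which three sections of $H$ are local coordinates.
\end{lem}

\begin{proof}
By \cite{JR} and \cite{PCS}, in any other case the anticanonical image is a surface of minimal degree $g$, or a three-dimensional rational normal scroll (possibly a cone) of degree $g-1\ge2$. Write $-K_X=rH$, with $H$ the generator of $\Cl X=\Pic X$. A scroll of degree $e\geq\max(2,g-1)$ would give $r\ge e$, whence $2e\ge 2g-2\ge e^3$, which is false. The Veronese surface would give $r\ge2$ and $(-K_X)^3=6$, which is also false. For the Veronese cone we get $r=2$ and $H^3=1$. The preimage of the vertex is then cut out by three sections of $H$ in a scheme of length one.
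\end{proof}

We call $X$ a \emph{double quadric} if $W$ is a quadric. Fix a general pencil in $|-K_X|$. Its base curve $B$ is smooth of genus $g$ and lies in $X_{\rm sm}$. Blowing it up gives a fibration $f\colon Z\to\PP^1$ with $\omega_Z=f^*\OO(-1)$. Therefore
\begin{equation}\label{eq:hodge}
f_*\omega_{Z/\PP^1}\cong\OO(1).
\end{equation}

\begin{lem}\label{lem:fibres}
If $X$ is a double quadric, two members of the pencil lie over tangent hyperplane sections of $W$, and each of these has two nodes at smooth points of $X$; we call them \emph{exceptional}. In all cases, every other singular member has just one singular point, and it is Du Val.
\end{lem}

\begin{proof}
Consider first a singular member which misses the singular points of $X$. By the theory of Lefschetz pencils, its hyperplane has one ordinary tangency with $X$ (for an embedding), or with $W$ or the branch surface (for a double cover), or else it is a general hyperplane through the vertex of the Veronese cone. Each of these gives one node, except that a tangency with the quadric gives two.

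Any other singular member is general among those through one singular point $x$ of $X$, and it is smooth elsewhere by Bertini's theorem. Near $x$ it is cut out by a general linear combination of generators of the ideal $\mathfrak a=\mathfrak m_{\varphi(x)}\OO_{X,x}$. By inversion of adjunction \cite[Theorem 5.50]{KM}, such a surface is Du Val if and only if every exceptional divisor $E$ over $x$ has discrepancy at least $\operatorname{ord}_E\mathfrak a$. This holds with $\mathfrak m_x$ in place of $\mathfrak a$, because $x$ is compound Du Val. For an embedding, $\mathfrak a=\mathfrak m_x$. For a double cover, $X$ is locally $w^2=h(z_1,z_2,z_3)$ with $\mathfrak a=(z_1,z_2,z_3)$ and $h\in\mathfrak a^2$, so that $\operatorname{ord}_E\mathfrak a=\operatorname{ord}_E\mathfrak m_x$.
\end{proof}

Let $S$ be a smooth member. It is a K3 surface; put $\Lambda=H^2(S,\ZZ)=H_2(S,\ZZ)$, and write $U$ for the hyperbolic plane.

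\begin{defn}\label{def:MT}
If $X$ is a double quadric, let $M\cong U(2)$ be the primitive sublattice of $\Lambda$ spanned by the pullbacks of the two rulings under $S\to\PP^1\times\PP^1$. Otherwise let $M\cong\langle2d\rangle$ be the primitive sublattice of rank one containing $-K_X|_S$; note that $g\ge d+1$. In both cases put $\nu=\rk M$ and $T=M^\perp$.
\end{defn}

The lattice $T$ has signature $(2,20-\nu)$ and is preserved by monodromy. Denote by $w_t$ the local monodromy at $t\in\PP^1$, and by $e_t$ the rank of $w_t-1$ on $T$.

\begin{lem}\label{lem:NL}
The monodromy representation $T_\QQ$ is irreducible. For a very general member of the pencil, no nonzero class in $T$ is algebraic.
\end{lem}

\begin{proof}
The pencil has the same monodromy group as the full linear system. By Deligne's invariant cycle theorem, the invariants in $\Lambda_\QQ$ come from $H^2(\tX,\QQ)$. Since $\Cl X$ has rank one, they are spanned by $K_X|_S$. Thus $T_\QQ$ is semisimple and has no invariants.

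The perverse sheaf $\varphi_*\IC_X$ is simple if $\varphi$ is an embedding. For a double cover it is the sum of $\IC_W$ and a simple anti-invariant summand, and $T_\QQ$ is the anti-invariant part of $\Lambda_\QQ$. The Radon transform is an equivalence on perverse sheaves modulo constant ones \cite{Brylinski}. So the local system of middle cohomology groups of the general hyperplane sections of a simple perverse sheaf has at most one nonconstant irreducible constituent. This proves the first claim. The algebraic classes in $T_\QQ$ on a very general member form a subrepresentation, which is proper because $h^{2,0}(S)=1$.
\end{proof}

\begin{lem}\label{lem:Euler}
The sum $\sum' e_t$, taken over the non-exceptional singular members, is at least $44$ if $X$ is a double quadric, and at least $42+2g$ otherwise.
\end{lem}

\begin{proof}
Let $j\colon P^\circ\to\PP^1$ be the open set over which $f$ is smooth, and put $Z^\circ=f^{-1}(P^\circ)$. Since $T_\QQ$ is self-dual without invariants, the Euler characteristic of $j_*T_\QQ$ gives
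\[
\sum_t e_t=2\rk T+\dim H^1(\PP^1,j_*T_\QQ).
\]
We claim that the last term is at least $2g$. The local system $M_\QQ$ is trivial, or is the sum of a trivial one and a quadratic character ramified at two points. So $H^1(\PP^1,j_*M_\QQ)=0$, and we may replace $T$ by $\Lambda$ in the claim.

All fibres $Z_t$ are K3 surfaces with Du Val singularities, so $H^1(Z_t,\QQ)=H^3(Z_t,\QQ)=0$. By the Leray spectral sequence, the restriction $H^3(Z,\QQ)\to H^3(Z^\circ,\QQ)$ factors through $H^1(\PP^1,j_*\Lambda_\QQ)$. The exceptional divisor $B\times\PP^1$ gives a Gysin map $\gamma\colon H^1(B,\QQ)\to H^3(Z,\QQ)$, which preserves the intersection form up to sign. Suppose that $\gamma(\eta)$ vanishes on $Z^\circ$. On a resolution of $Z$ it is then dual to a cycle supported on singular fibres. Every $\gamma(\eta')$ restricts to zero on these fibres, since $H^3(Z_t,\QQ)=0$. Hence $\eta\cdot\eta'=0$ for all $\eta'$, and $\eta=0$. The claim follows.

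For a double quadric we obtain $\sum e_t\ge 40+6$. At each of the two exceptional members, $w_t-1$ has rank two on $\Lambda$ and rank one on $M$, so $e_t=1$.
\end{proof}

Now suppose that $\AM(X)$ has an element of order $m$. Choose a homomorphism $H_2(\tX,\ZZ)\to\ZZ/m$ which is surjective on the torsion subgroup, and let
\[
\alpha\colon\Lambda\to H_2(\tX,\ZZ)\to\ZZ/m
\]
be the composite. It is invariant under monodromy.

\begin{lem}\label{lem:surjective}
The restriction of $\alpha$ to $T$ is surjective.
\end{lem}

\begin{proof}
The group $H_2(\tX,X_{\rm sm};\ZZ)$ is $H^4$ of the exceptional set, and so is torsion free. The map $\Lambda\to H_2(X_{\rm sm},\ZZ)$ is onto by the Lefschetz theorem for quasi-projective varieties \cite[Part II, \S1.2]{GM}. So every torsion class of $H_2(\tX,\ZZ)$ comes from an element of $\Lambda$, which is necessarily orthogonal to $K_X|_S$. This finishes the proof if $\nu=1$. For a double quadric, a vanishing cycle $\delta$ of an exceptional member has degrees $1$ and $-1$ on the two rulings. Hence $(K_X|_S)^\perp=T+\ZZ\delta$, and $\alpha(\delta)=0$.
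\end{proof}

The vanishing cycles of a non-exceptional singular member $Z_t$ span a root lattice $R_t\subset T$, and $w_t$ lies in its Weyl group \cite{Brieskorn}. The next lemma adapts a standard argument on centralizers in simply connected groups (compare \cite{Steinberg}).

\begin{lem}\label{lem:Steinberg}
The monodromy $w_t$ is a product of reflections in roots $\beta\in R_t$ with $\alpha(\beta)=0$.
\end{lem}

\begin{proof}
Write $R=R_t$ and $w=w_t$, and let $x$ be the singular point of $Z_t$. The second homology of the Milnor fibre is $R$, and its second homology relative to the boundary is $R^\vee$. Transporting a relative cycle once around $t$ shows that its variation bounds in $X_{\rm sm}$. So $\alpha$ vanishes on $(w-1)R^\vee$.

Choose $a\in R_\QQ$ with $a\cdot y\equiv\alpha(y)/m \pmod\ZZ$ for all $y\in R$. Then $(w^{-1}-1)a$ pairs integrally with $R^\vee$, and so lies in $R$. Thus $a$ is fixed by an element of the affine Weyl group with linear part $w^{-1}$. The stabilizer of a point in that group is generated by reflections \cite[Chapter V, \S3.3]{Bourbaki}. Their linear parts are reflections in roots $\beta$ with $a\cdot\beta\in\ZZ$.
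\end{proof}

\section{The Root Inequality}\label{s:Inequality}

For a positive definite even lattice $L$, let $r(L)$ be the number of its vectors of norm $2$. In an indefinite lattice, a \emph{root} is a vector of norm $-2$. We use the following theorem; see \cite{Borcherds}, \cite[Theorem 1.2]{BKPS} and \cite[\S6]{GHS}.

\begin{thm}\label{thm:Borcherds}
Let $T'$ be a primitive sublattice of signature $(2,n)$, with $n\ge3$, of the even unimodular lattice $II_{2,26}$, and let $L(-1)$ be its orthogonal complement. Let $\Omega$ be a component of $\{\omega\in T'_\CC:\omega^2=0,\ \omega\cdot\bar\omega>0\}$. There is a holomorphic function $\Psi$ on $\Omega$, homogeneous of degree $-k$ with $k=12+r(L)/2$, which changes sign under reflection in any root of $T'$, and whose zeros lie on hyperplanes orthogonal to nonzero vectors of $T'$.
\end{thm}

Put $T_\alpha=\ker(\alpha|_T)$.

\begin{prop}\label{prop:inequality}
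Let $L$ be a positive definite even lattice of rank $6+\nu$ whose discriminant quadratic form is isomorphic to that of $T_\alpha$. Then
\begin{equation}\label{eq:main}
{\sum}'e_t\le 24+r(L).
\end{equation}
Consequently $r(L)\ge20$ if $X$ is a double quadric, and $r(L)\ge18+2g$ otherwise.
\end{prop}

\begin{proof}
Gluing along the discriminant groups embeds $T_\alpha$ primitively in $II_{2,26}$ with complement $L(-1)$ \cite[\S1.6]{Nikulin}. Let $\Psi$ be given by Theorem \ref{thm:Borcherds}, on the component $\Omega$ that contains the periods of the pencil.

By Lemma \ref{lem:Steinberg}, the non-exceptional local monodromies lie in the normal subgroup of $O(T_\alpha)$ generated by reflections in roots. Modulo this subgroup, the monodromy group is generated by an element $\sigma$ with $\sigma^2=1$. Here $\sigma$ is the monodromy at one exceptional member if $X$ is a double quadric, and $\sigma=1$ otherwise. The function $\Psi\circ\sigma$ also has the properties listed in Theorem \ref{thm:Borcherds}, and
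\[
\Phi=\Psi^2\cdot(\Psi\circ\sigma)^2
\]
is invariant under monodromy. If $\omega$ is a local generator of $f_*\omega_{Z/\PP^1}$, then $\Phi(\omega)\,\omega^{\otimes4k}$ does not depend on $\omega$. By \eqref{eq:hodge} it is a section of $\OO(4k)$ over $P^\circ$, and by Lemma \ref{lem:NL} it is not identically zero.

Let $t$ be a coordinate centred at a singular member. After a base change $t=s^b$ the family has a simultaneous resolution \cite{Brieskorn}, on which $\omega$ is a nowhere vanishing relative $2$-form. So the period $\omega(s)\in\Omega$ is holomorphic at $s=0$, and our section extends holomorphically.

Suppose that the member is not exceptional. Let $\Delta$ be the root system formed by the roots of $R_0\cap T_\alpha$, and let $\ell$ be its rank. By Lemma \ref{lem:Steinberg}, $w_0$ belongs to the Weyl group of $\Delta$, and hence $\ell\ge e_0$. Let $\eta(s)$ be the projection of $\omega(s)$ to the span of $\Delta$. Then $\eta(0)=0$, and every Weyl-invariant polynomial in $\eta(s)$ is a holomorphic function of $t$. If $f_1,\dots,f_\ell$ are basic invariants, then
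\[
\prod_{\beta\in\Delta^+}(\beta\cdot\eta)^2=\text{const}\cdot\det(df_i\cdot df_j)(\eta).
\]
The entries of this matrix are invariant polynomials without constant term, so the left side is $O(|t|^\ell)$. Both $\Psi$ and $\Psi\circ\sigma$ vanish on each hyperplane $\beta^\perp$ with $\beta\in\Delta$, and are therefore divisible by $\prod_{\beta\in\Delta^+}(\beta\cdot\omega)$. It follows that our section vanishes to order at least $2e_0$.

Summing over the pencil gives $2\sum'e_t\le4k$, which is \eqref{eq:main}. The last statement follows from Lemma \ref{lem:Euler}.
\end{proof}

\section{Auxiliary result on lattices}\label{s:Lattice}

Let $M$ be $\langle2d\rangle$ or $U(2)$, primitively embedded in the K3 lattice $\Lambda$, and put $\nu=\rk M$ and $T=M^\perp$. A subscript $p$ will denote tensor product with $\ZZ_p$. We use Witt's theorem over $\ZZ_p$: an isometry between two primitive sublattices of an even unimodular $\ZZ_p$-lattice extends to the whole lattice \cite[\S4]{Kneser}.

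\begin{defn}
If $M=U(2)$, put $L_0=D_8$. If $M=\langle2d\rangle$, let $L_0=v^\perp\subset E_8$, where $v$ is primitive of norm $2d$. For instance one may take $v=(1,1,x_1,x_2,x_3,x_4,0,0)$ with $\sum x_i^2=2d-2$.
\end{defn}

We have $r(D_8)=112$. The roots orthogonal to $v$ form a parabolic subsystem of $E_8$. It is $E_7$, with $126$ roots, if $d=1$, and it has at most $84$ roots if $d\ge2$.

Over $\ZZ_p$ there are isometries $E_8\cong U^4$ and $D_8\cong U(2)\oplus U^3$. Hence $P=U_p^{3+\nu}$ contains $M_p$ primitively with orthogonal complement $L_{0,p}$. By Witt's theorem we may identify
\begin{equation}\label{eq:local}
\Lambda_p=P\oplus U_p^{8-\nu},\qquad T_p=L_{0,p}\oplus U_p^{8-\nu}.
\end{equation}
Define
\[
c_2=\frac97,\qquad c_p=\frac{p^3+p+2}{p^3-1}\quad(p\text{ odd}),\qquad c(m)=\frac1m\prod_{p\mid m}c_p.
\]

\begin{prop}\label{prop:lattice}
Let $\alpha\colon\Lambda\to\ZZ/m$ be surjective on $T$. There is a sublattice $L\subset L_0$ of finite index which has the same discriminant quadratic form as $T_\alpha=\ker(\alpha|_T)$ and satisfies
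\[
r(L)\le c(m)\,r(L_0)+\varepsilon.
\]
Here $\varepsilon=2$ if $M=\langle2d\rangle$ with $d\ge3$, and $\varepsilon=0$ otherwise.
\end{prop}

\begin{proof}
We average over a family of sublattices. Let $p$ divide $m$, and let $q$ be the exact power of $p$ that divides it. Represent $\alpha \bmod q$ by a vector $u\in\Lambda_p$. Surjectivity on $T$ means that $u\notin M_p+p\Lambda_p$. Let $A_p$ be the set of $a\in P/qP$ such that
\[
a\notin M_p+pP,\qquad a\cdot x\equiv u\cdot x\quad(x\in M),\qquad a^2/2\equiv u^2/2\pmod q.
\]
By Hensel's lemma, each $a\in A_p$ has a lift to $P$ for which these congruences are equalities. Witt's theorem gives an isometry of $\Lambda_p$ which fixes $M_p$ and takes $u$ to this lift. So by \eqref{eq:local},
\[
(T_\alpha)_p\cong\{y\in L_{0,p}:a\cdot y\equiv0 \bmod q\}\oplus U_p^{8-\nu}.
\]
Thus every element of $\prod_{p\mid m}A_p$ cuts out a sublattice $L\subset L_0$ with the required discriminant form.

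Choose a hyperbolic basis $e_i,f_i$ of $P$ such that $M_p$ has a basis of the form $e_i+\sum_{j\le\nu}b_{ij}f_j$, for $i\le\nu$. Write $a=\sum(x_ie_i+y_if_i)$. The linear conditions determine $y_1,\dots,y_\nu$ in terms of $x_1,\dots,x_\nu$. The quadratic condition then takes the form
\begin{equation}\label{eq:quadric}
xy+x'y'+x''y''\equiv n\pmod q,
\end{equation}
where the unknowns are the last six coordinates and $n$ depends on $x_1,\dots,x_\nu$. Counting only the solutions with $(x,x',x'')\not\equiv0\pmod p$, we find
\[
|A_p|\ge q^{\nu+5}(1-p^{-3}).
\]

Let $\beta\in L_0$ have norm $2$, and assume that $\beta\notin M_p+pP$. By Witt's theorem we can choose the basis so that also $\beta=e_{\nu+1}+f_{\nu+1}$. The condition $a\cdot\beta\equiv0$ reads $y=-x$, and \eqref{eq:quadric} becomes
\[
x'y'+x''y''\equiv n+x^2\pmod q.
\]
For fixed $n$ and $x$ this has $q^3(1-p^{-2})$ solutions if $n+x^2$ is a unit. In general, sorting the pairs $(x',x'')$ by valuation shows that it has at most $q^3(1+p^{-1})$ solutions. The proportion of $x$ for which $p$ divides $n+x^2$ is at most $\theta$, where $\theta=1/2$ for $p=2$ and $\theta=2/p$ for odd $p$. The proportion of $a\in A_p$ with $a\cdot\beta\equiv0$ is therefore at most
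\[
\frac1q\cdot\frac{(1-\theta)(1-p^{-2})+\theta(1+p^{-1})}{1-p^{-3}}=\frac{c_p}{q}.
\]
If our assumption on $\beta$ holds for all $p\mid m$, then $\beta$ lies in $L$ with probability at most $c(m)$.

Finally, suppose that $\beta\in M_p+pP$. Then $\beta\cdot L_0\subset p\ZZ$, so $p=2$. No root of $E_7$, $D_7$ or $D_8$ has this property, so $M=\langle2d\rangle$ with $d\ge3$, and $\beta\equiv v \pmod{2E_8}$. At most two roots of $E_8$ satisfy this congruence. The average of $r(L)$ is thus at most $c(m)r(L_0)+\varepsilon$.
\end{proof}

\section{Examples}\label{s:Examples}

In this section $m\in\{4,5,6\}$ and $n=2m$. A \emph{prime} Fano threefold is a smooth one whose Picard group is generated by $H=-K$. Those of genus $8$, $10$ and $12$ are unirational, and are intersections of quadrics in their anticanonical embeddings. A line on one of them has normal bundle $\OO\oplus\OO(-1)$ or $\OO(1)\oplus\OO(-2)$. For these facts see \cite[Chapter 4]{IP}. For the existence of K3 surfaces with a given Picard lattice of small rank, and for Saint-Donat's results on their projective models, see \cite{Huybrechts}.

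\begin{lem}\label{lem:pair}
There are a prime Fano threefold $V$ of genus $n$ and a smooth $S\in|H|$ such that $\Pic S=\ZZ H\oplus\ZZ F$, with $F^2=0$ and $H\cdot F=n$. The class $N=H-F$ is that of a smooth rational curve of degree $n-2$, and $|F|$ is a genus one pencil all of whose members are integral.
\end{lem}

\begin{proof}
We have $H^2=2n-2$ and $(aN+bF)^2=2a(nb-a)$, so the only roots of this lattice are $\pm N$. On a K3 surface with this Picard lattice and with $H$ nef, it follows that $H$ is ample and that $N$ is the only $(-2)$-curve. The effective classes are then the nonnegative combinations of $N$ and $F$. This gives the last sentence of the lemma.

The only decomposition of $H$ into two nonzero effective classes is $N+F$, and $h^0(N)h^0(F)=2<h^0(H)$. So $(S,H)$ is Brill--Noether general in the sense of Mukai. For $n=8$ and $n=10$, Mukai's theorem \cite[Theorem 3.10]{MukaiFano} says that such a surface is a transverse linear section of $\operatorname{Gr}(2,6)$, respectively of the five-dimensional adjoint variety of $G_2$. A general three-dimensional linear section $V$ containing $S$ is smooth along $S$, and is smooth elsewhere by Bertini's theorem.

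For $n=12$ we start from a K3 surface $S_0$ whose Picard lattice has a basis $h,c,F$ with Gram matrix
\[
\begin{pmatrix}6&6&12\\6&-2&0\\12&0&0\end{pmatrix},
\]
and with $h$ nef. A class $xh+yc+zF$ is orthogonal to $h$ when $x+y+2z=0$. Its norm is then $-6x^2-2y^2$, which cannot be $-2$ since $x\equiv y \pmod 2$. So $h$ is ample, and all curves on $S_0$ have $h$-degree divisible by $6$. Therefore $h$ embeds $S_0$ in $\PP^4$ as the intersection of a quadric $Q$ and a cubic. The quadric is smooth, as otherwise its planes would cut cubic curves on $S_0$. The roots $c$ and $\Gamma=2h-c$ have degree $6$, so they are smooth rational curves. Moreover $H^1(Q,\mathcal I_\Gamma(2))=H^1(S_0,\OO(c))=0$, so $\Gamma$ is quadratically normal.

By \cite[Theorem 2.6]{KP}, the blow-up of a smooth quadric along a smooth quadratically normal rational sextic is a flop of the blow-up of a prime Fano threefold $V_0$ of genus $12$ along a conic. The map to $V_0$ is given by quintics singular along the sextic. The strict transform of $S_0$ is an anticanonical divisor, and the anticanonical class restricts on it to $3h-\Gamma=h+c$. This class is ample, so $S_0$ contains no flopping curve and hence meets none. Thus $S_0$ maps onto a hyperplane section of $V_0$ by the complete linear system of $H=5h-2\Gamma=h+2c$. Here $H\cdot c=2$ and every other curve has $H$-degree at least $6$, so $H$ is very ample by Saint-Donat's criterion. We have realized $S_0$ as a smooth hyperplane section of $V_0$.

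The sublattice $\ZZ H\oplus\ZZ F$ is primitive, and $H\cdot F=12$. By Beauville \cite{Beauville}, the map from deformations of the pair $(V_0,S_0)$ to deformations of $(S_0,H)$ is smooth. So there is a nearby pair $(V,S)$ for which $\Pic S$ is exactly this sublattice.
\end{proof}

Let $Y$ be the blow-up of $V$ along $N$, with exceptional divisor $E$. The strict transform of $S$ lies in $|-K_Y|=|H-E|$, and $-K_Y|_S=F$. Since $H^1(Y,\OO_Y)=0$, the anticanonical system is a net without base points. It defines a genus one fibration
\[
\pi\colon Y\to\PP^2,\qquad \omega_Y=\pi^*\OO(-1),
\]
whose fibres have $H$-degree $n$, and $S$ is the preimage of a line. As $Y$ has Picard number two, $\pi$ contracts no divisor to a point and is therefore flat. The closed set over which the fibre is not integral misses a line, so it is finite.

A component of the Hilbert scheme of $V$ through $N$ has dimension at least $H\cdot N=n-2$. Every smooth rational curve of this degree lies on at least three independent hyperplanes, so the net and the surface $S$ deform with $N$. We may therefore take $N$ very general in this component. All the properties above persist, with $S$ the preimage of a very general line.

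\begin{lem}\label{lem:multiplicities}
In every fibre of $\pi$, the multiplicities of the components have greatest common divisor one.
\end{lem}

\begin{proof}
Suppose that for general $N$ there is a fibre $Y_b$ whose multiplicities are all divisible by a prime $p$. The rulings of $E$ map onto lines of $\PP^2$. Any other curve in $E$ has $H$-degree at least $n-2>n/2$. So $Y_b\cap E$ is finite. For a general line $l$ through $b$, the surface $\pi^{-1}(l)$ thus contains no ruling. It maps isomorphically onto a hyperplane section $\Sigma$ of $V$ which is smooth along $N$. By Bertini's theorem the singular points of $\Sigma$ lie on $Y_b$. Every component of $Y_b$ meets $E$, so they are finite in number.

The curve $N$ is rigid in $\Sigma$. As $N$ and $l$ vary, the surfaces $\Sigma$ therefore sweep out a subvariety of dimension at least $n-1$ in $|H|=\PP^{n+1}$. Let $\Sigma=\{s=0\}$ be general in a component of maximal dimension, and let $\Theta\subset H^0(V,H)$ be the affine tangent space there. It has codimension at most two, so its common zeros form a linear space $\Pi$ of dimension at most one.

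Each singular point $x$ of $\Sigma$ moves with $\Sigma$. Differentiating the equations $s(x)=0$ and $ds(x)=0$ shows that every $\dot s\in\Theta$ vanishes at $x$, and that $d\dot s$ vanishes on the kernel of the Hessian of $s$. So this kernel is tangent to $\Pi$, and $x$ is a singularity of type $A_i$. As $\Sigma$ is general, the type is locally constant in the family. Hence $\Theta$ vanishes on the scheme $\tau=\{s=ds=0\}$, that is, $\tau\subset\Pi$. Suppose that $\tau$ has length at least $4$. Then $\Pi$ is a line contained in $V$ and in $\Sigma$, and $ds$ is a nonzero section of its twisted conormal bundle vanishing on $\tau$. That bundle is $\OO(1)\oplus\OO(2)$ or $\OO\oplus\OO(3)$, so this is impossible.

The minimal resolution of $\Sigma$ is thus a K3 surface with at most three exceptional curves. Its fibre over $b$ is a non-multiple Kodaira fibre in which all the non-exceptional components have multiplicity divisible by $p$. But by Kodaira's list, a non-multiple fibre with one multiplicity divisible by $p$ has at least four that are prime to $p$. This is a contradiction.
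\end{proof}

Let $K=\CC(\PP^2)$, let $C$ be the generic fibre of $\pi$, and let $J$ be its Jacobian. Then $\Pic C=\ZZ H$. For a closed point $b\in\PP^2$, let $K_b$ be the fraction field of the henselian local ring at $b$. A transverse slice through a general point of a component of $Y_b$ of multiplicity $e$ gives a zero-cycle of degree $e$ on $C$ over $K_b$. So Lemma \ref{lem:multiplicities} shows that
\begin{equation}\label{eq:localpoints}
C(K_b)\neq\emptyset\qquad\text{for every } b.
\end{equation}

The fibres of $\pi$ over points of codimension one are geometrically integral. An element of $\Br K$ which is split by $C$ therefore has no residues on $\PP^2$, and is zero. Hence every $K$-point of the Picard scheme of $C$ comes from $\Pic C$. It follows that $J(K)=0$ and that $[C]\in H^1(K,J)$ has order exactly $n$.

Let $C'=\Pic^m_{C/K}$, so that $[C']=m[C]$ has order two. Let $\pi'\colon Y'\to\PP^2$ be a projective, $\QQ$-factorial, terminal, relatively minimal model with generic fibre $C'$. The map $x\mapsto\OO(mx)$ makes $Y$ dominate $Y'$, so $Y'$ is unirational.

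\begin{lem}\label{lem:model}
The fibres of $\pi'$ over points of codimension one are geometrically integral, and $\omega_{Y'}=\pi'^*\OO(-1)$. The threefold $Y'$ is factorial of Picard number two.
\end{lem}

\begin{proof}
By \eqref{eq:localpoints}, the $J$-torsors $C$ and $C'$ become isomorphic over an \'etale neighbourhood of any point of $\PP^2$. Over this neighbourhood $Y$ and $Y'$ are birational terminal minimal models, so they are isomorphic in codimension one \cite[Corollary 3.54]{KM}. This gives the first claim. It also shows that $\pi'$ contracts no divisor to a point, and that $\omega_{Y'}$ is the pullback of the line bundle $\pi'_*\omega_{Y'}$. Both this bundle and $\pi_*\omega_Y$ are subsheaves of the constant sheaf $H^0(J,\omega_J)\otimes_K\Omega^2_K$. They agree \'etale locally, so they are equal. Finally, $\Cl Y'$ is an extension of $\Pic C'$ by $\Pic\PP^2$, and $\Pic C'\cong\ZZ$ because $J(K)=0$.
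\end{proof}

\begin{prop}\label{prop:class}
The group $\AM(Y')$ has an element of order $m$.
\end{prop}

\begin{proof}
The field $K$ has cohomological dimension two, so the Hochschild--Serre spectral sequence gives an exact sequence
\[
\Br K\to\Br C'\to H^1(K,J)/\langle[C']\rangle\to0.
\]
Let $\gamma\in\Br C'$ lift $[C]$, which has order $m$ in the group on the right. It is enough to choose the lift so that it is unramified at every divisorial valuation of $\CC(Y')$.

By \eqref{eq:localpoints}, over each $K_b$ the class $\gamma$ comes from some $\beta_b\in\Br K_b$. Let $D\subset\PP^2$ be an irreducible curve. Taking $b\in D$, we see that the residue of $\gamma$ along $\pi'^{-1}(D)$ dies over the algebraic closure of $\CC(D)$. By geometric integrality it comes from a unique $\chi_D\in H^1(\CC(D),\QQ/\ZZ)$, and the restrictions of the $\chi_D$ to the branches through any point $b$ are the residues of $\beta_b$. So the $\chi_D$ satisfy the reciprocity law at every point. By \cite[Theorem 1]{AM} they are the residues of an element of $\Br K$. After subtracting this element from $\gamma$, we may assume that all $\chi_D$ vanish. By purity, all $\beta_b$ then vanish too.

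Let $v$ be a divisorial valuation of $\CC(Y')$. If its centre on $\PP^2$ is a closed point $b$, then the henselization at $v$ contains $K_b$, and $\gamma$ vanishes over it. Otherwise its centre $\xi$ has codimension at most one. Over the local ring of $\xi$, the scheme $Y'$ is regular and proper, and $\gamma$ extends to it by purity. In both cases $\gamma$ is unramified at $v$.
\end{proof}

\begin{prop}\label{prop:Fano}
The threefold $Y'$ is birational to a factorial Fano threefold of Picard number one.
\end{prop}

\begin{proof}
By Lemma \ref{lem:model}, the cone of curves of $Y'$ has two rays. One is contracted by $\pi'$, and the other is $K_{Y'}$-negative. By Cutkosky's classification \cite{Cutkosky}, the contraction $Y'\to X$ of the second ray is one of the following: a conic bundle; a del Pezzo fibration; the contraction of a plane with normal bundle $\OO(-2)$; or a divisorial contraction onto a factorial terminal threefold. In the last case $X$ has Picard number one and $-K_X$ is effective and nonzero, so $X$ is Fano. We exclude the other three.

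A conic bundle has only $2$-torsion (Lemma \ref{lem:fibrations} below), contrary to Proposition \ref{prop:class}. On a plane with normal bundle $\OO(-2)$, the class $-K_{Y'}$ restricts to $\OO(1)$. Such a plane would be a section of $\pi'$, whereas $[C']\ne0$.

For the remaining case, let $l$ be a very general line, with preimages $S\subset Y$ and $S'\subset Y'$. The K3 surface $S'$ is birational, hence isomorphic, to the moduli space of stable sheaves on $S$ with Mukai vector $\mathbf v=(0,F,m)$. By \cite[Theorem 1.5]{MukaiK3}, $\Pic S'\cong\mathbf v^\perp/\ZZ\mathbf v$, where the complement is taken in the algebraic Mukai lattice of $S$. This lattice has rank two and contains the class of $(2,H,m)$, whose square is $2n-2-4m=-2$. So $S'$ contains a $(-2)$-curve, and its nef cone has at most one isotropic ray. A del Pezzo fibration on $Y'$ would restrict to a morphism from $S'$ to a curve which does not contract the fibres of $\pi'$. This would give a second isotropic ray.
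\end{proof}

\section{Proof of Main Theorem}

We first record the known facts about fibrations.

\begin{lem}\label{lem:fibrations}
Let $X$ be a rationally connected projective threefold. If $X$ is birational to a conic bundle, then $\AM(X)$ is killed by $2$. If it is birational to a del Pezzo fibration, then every element of $\AM(X)$ has order at most $6$.
\end{lem}

\begin{proof}
Every Brauer class on a conic comes from the base field, which is here the function field of a rational surface. If the class is unramified on the threefold, then its residues on the surface are killed by $2$, and hence so is the class. For a del Pezzo surface $G$ over $k=\CC(t)$, Tsen's theorem embeds $\Br G$ in $H^1(k,\Pic G_{\bar k})$. The possibilities for the latter group are listed in \cite[Theorem 4.1]{Corn}, and each has exponent at most $6$.
\end{proof}

\begin{lem}\label{lem:smoothing}
Let $X$ be a nodal Fano threefold. There is an arbitrarily small deformation $X'$ of $X$ which is factorial, has the same Picard number, and admits a surjection $\AM(X')\to\AM(X)$.
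\end{lem}

\begin{proof}
The nodes of a nodal Fano threefold can be smoothed independently (\cite[\S4]{Friedman}, \cite[Propositions 3 and 4]{Namikawa}). For a subset $I$ of the nodes, let $X_I$ be a small deformation which retains exactly the nodes in $I$. Let $\delta_i\in H_3(X_\emptyset,\ZZ)$ be the vanishing cycles. Then $b_2(X_I)=b_2(X_\emptyset)$, and there is an exact sequence of integral homology groups
\[
0\to H_4(X_\emptyset)\to H_4(X_I)\to\ZZ^I\xrightarrow{(\delta_i)}H_3(X_\emptyset)\to H_3(X_I)\to0.
\]
Blowing up the nodes replaces them by smooth quadric surfaces, and this does not change the torsion of $H_3$. So $\AM(X_I)=\Tors H_3(X_I)$. Also $\rk\Cl X_I=b_4(X_I)$ and $\rk\Pic X_I=b_2(X_I)$, so $X_I$ is factorial exactly when the $\delta_i$ with $i\in I$ are linearly independent. Choose $I$ so that they form a basis of the rational span of all the vanishing cycles, and put $X'=X_I$. The surjection $H_3(X')\to H_3(X)$ has finite kernel, so it is surjective on torsion.
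\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
Part (2) for $m=4,5,6$ follows from Propositions \ref{prop:class} and \ref{prop:Fano}. Multiples of an element of order $6$ give the other cases.

For part (1), Lemma \ref{lem:smoothing} allows us to assume that $X$ is factorial; very ampleness of $-K_X$ persists under small deformations because $H^1(X,-K_X)=0$.

Suppose first that $X$ has Picard number one, and that $\AM(X)$ has an element of order $m$. Combining Lemma \ref{lem:surjective} with Propositions \ref{prop:inequality} and \ref{prop:lattice}, and using $g\ge d+1$, we obtain one of the following inequalities.
\[
\begin{array}{ll}
M=\langle2\rangle:&22\le126\,c(m),\\[2pt]
M=\langle4\rangle:&24\le84\,c(m),\\[2pt]
M=\langle2d\rangle,\ d\ge3:\qquad&26\le84\,c(m)+2,\\[2pt]
M=U(2):&20\le112\,c(m).
\end{array}
\]
If $m\ge7$, then after passing to a multiple of the element we may assume that $m$ is a prime $p\geq7$ or one of $8,9,10,12,15,25$. We have $c(p)\le c(7)=176/1197$, and the other six values of $c(m)$ are
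\[
\frac9{56},\quad\frac{16}{117},\quad\frac{297}{2170},\quad\frac{12}{91},\quad\frac{176}{2015},\quad\frac{33}{775}.
\]
All of these are at most $9/56$. Since $126\cdot9/56<22$ and $112\cdot9/56<20$, each of the four inequalities fails. Hence $m\le6$.

Now let $-K_X$ be very ample. Then $X$ is not a double quadric. If $M=\langle2\rangle$, then $(-K_X)^3=2r^2$, where $-K_X|_S$ is $r$ times the generator of $M$. By the surjectivity of $\Lambda\to H_2(X_{\rm sm},\ZZ)$, the class $-K_X$ is divisible by $r$ in $\Cl X=\Pic X$, so $r^3\le 2r^2$. But a class of square $2$ on a K3 surface is not very ample, and neither is its double. So $M=\langle2d\rangle$ with $d\ge2$. As $c(5)=33/155<c(6)=24/91$ and $84\cdot24/91<24$, the orders $5$ and $6$ are excluded too.

Next suppose that $X$ has Picard number two. If one of its two extremal contractions is a fibration, we apply Lemma \ref{lem:fibrations}. Otherwise both are divisorial \cite{Cutkosky}. Each exceptional divisor is negative on its own ray, and is therefore positive on the other. So the two divisors meet along a curve, and they cannot both be contracted to points. The contraction of a divisor to a curve has as target a factorial Fano threefold of Picard number one, and we are in the previous case.

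Finally, suppose that the Picard number is at least three. By Namikawa \cite{Namikawa}, $X$ deforms to a smooth Fano threefold. By de Fernex and Hacon \cite{dFH}, the Picard number and the nef cone are constant in a deformation of a factorial terminal Fano threefold. By the classification of Mori and Mukai \cite{MM}, every smooth Fano threefold of Picard number at least three has a morphism onto a curve or a surface. So $X$ carries a nonzero nef divisor which is not big. By the base point free theorem, a multiple of it defines a fibration whose general fibre is $\PP^1$ or a del Pezzo surface. Lemma \ref{lem:fibrations} completes the proof.
\end{proof}

\end{document}
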